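\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{assum}[theorem]{Assumption}

\def\eps{\epsilon}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\Z{\mathbb Z}
\def\wst{\mathsf{WST}}
\def\mst{\mathsf{MST}}
\def\ust{\mathsf{UST}}
\def\Reff{\mathcal R_{\mathrm{eff}}}
\def\cond{\mathbf c}
\def\one{\mathbf 1}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cH{\mathcal H}
\def\cT{\mathcal T}
\def\negl{\mathrm{negl}}
\DeclareMathOperator{\diam}{diam}

\title{The diameter of weighted spanning trees on high-dimensional graphs at every temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

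\begin{document}
\maketitle

\begin{abstract}
We determine the diameter of the weighted spanning tree with i.i.d.\ conductances $e^{-\beta U_e}$, up to polylogarithmic factors and for every $\beta\in[0,\infty]$, on high-dimensional tori, on the hypercube and on transitive expanders of large degree. For a graph with $n$ vertices and degree $d$, it is $n^{1/3}+\sqrt{nd/(d+\beta)}$. Hence the diameter exponent passes from its value $1/2$ for the uniform spanning tree to its value $1/3$ for the minimum spanning tree along the same curve on all of these graphs. Makowiec, Salvi and Sun conjectured this curve for the complete graph, and asked what happens on tori.

These results follow from one theorem on transitive graphs, whose only hypothesis is a spectral strengthening of the triangle condition for subcritical percolation. The main step is a bound on the spectrum of the network formed by the large subcritical clusters after sprinkling.
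\end{abstract}

\tableofcontents

\section{Introduction and results}

\subsection{\texorpdfstring{$\wst$}{WST}'s on random environments}

Locally, the random trees that interpolate between the uniform and the minimum spanning tree hardly notice which graph they live on. On all regular graphs of large degree, their local limit switches from one model to the other at the same place, up to a logarithmic factor \cite{Kus25}. In this paper, we show that on high-dimensional graphs the diameter is universal as well, and that it changes over a much longer range of parameters.

\begin{defi}
Let $G=(V,E)$ be a finite connected simple graph with i.i.d.\ labels $\{U_e\}_{e\in E}$, uniform on $[0,1]$. For $\beta\in[0,\infty)$ and given the labels, the \emph{weighted spanning tree} $\wst^\beta(G)$ equals the spanning tree $T$ with probability proportional to $\prod_{e\in T}e^{-\beta U_e}$.
\end{defi}

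For $\beta=0$ this is the uniform spanning tree $\ust(G)$. Its limit as $\beta\to\infty$ is the minimum spanning tree $\mst(G)$, which we also denote by $\wst^\infty(G)$. The probabilities in our theorems refer to the joint law of the labels and the tree.

The diameter of the $\ust$ has order $n^{1/2}$ on a wide class of high-dimensional graphs with $n$ vertices \cite{PR04,MNS21}. The diameter of the $\mst$ has order $n^{1/3}$ on the complete graph $K_n$ \cite{ABR09,ABGM17} and on the random $3$-regular graph \cite{AS21}. The interpolation was introduced independently by Makowiec, Salvi and Sun \cite{MSS24} and by K\'usz \cite{Kus24}. They found the exponent $1/2$ on $K_n$ for $\beta$ up to roughly $n$, and the exponent $1/3$ for $\beta$ above roughly $n^{4/3}$. The exponent $1/2$ is also known for weak disorder on expanders and on boxes of dimension at least five \cite{MSS23,MSS24}.

Conjecture~1.3 of \cite{MSS24} predicts the exponent $(1-\alpha)/2$ on $K_n$ for $\beta=n^{1+\alpha}$ and $0<\alpha<1/3$. Question~7 of that paper asks for the corresponding picture on other graphs, and on tori in particular. K\'usz \cite{Kus25} stresses that the existing analysis of the diameter, unlike that of the local limit, is tied to the complete graph.

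\subsection{The diameter on high-dimensional graphs}

For a $d$-regular graph $G$ with $n$ vertices, we write
\[
\Delta_\beta(G):=n^{1/3}+\sqrt{\frac{nd}{d+\beta}}.
\]
We consider three families of graphs.
\begin{itemize}
\item[(i)] \emph{The tori} $(\Z/L\Z)^D$ with $D>6$ fixed, in which two points are adjacent if their $\ell^1$-distance is at most a fixed range. We assume that the critical two-point function of percolation on the corresponding lattice $\Z^D$ has order $\|v\|^{2-D}$. This holds for the nearest-neighbor lattice if $D\ge11$ \cite{Har08,FH17}, and for every $D>6$ if the range is large \cite{HHS03}.
\item[(ii)] \emph{The hypercubes} $\{0,1\}^d$.
\item[(iii)] \emph{The transitive expanders} with $d\ge\log^5n$, that is, the vertex-transitive graphs of such degree on which simple random walk has spectral gap at least a fixed $\gamma>0$. This family contains all large complete graphs.
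\end{itemize}

\begin{theorem}\label{thm:examples}
For each of these families there are $c,C>0$ such that, for every member $G$ with $n\ge C$ vertices and every $\beta\in[0,\infty]$,
\[
\P\Big((\log n)^{-C}\Delta_\beta(G)\le\diam\wst^\beta(G)\le(\log n)^{C}\Delta_\beta(G)\Big)\ge1-e^{-c\log^2n}.
\]
\end{theorem}

\begin{corollary}[The diameter exponent]\label{cor:exponent}
Along any of these families, if $\beta=d\,n^{\alpha+o(1)}$, then with high probability
\[
\diam\wst^\beta(G)=
\begin{cases}
n^{1/2+o(1)}&\text{if }\alpha\le0,\\
n^{(1-\alpha)/2+o(1)}&\text{if }0\le\alpha\le1/3,\\
n^{1/3+o(1)}&\text{if }\alpha\ge1/3.
\end{cases}
\]
\end{corollary}

These results relate to the earlier work as follows.
\begin{itemize}
\item[$\circ$] On the torus of side length $L$, the diameter is $L^{D/3}+L^{D/2}/\sqrt{1+\beta}$ up to powers of $\log L$. This answers the part of \cite[Question~7]{MSS24} about the diameter exponent, in high dimensions. For $K_n$, Corollary~\ref{cor:exponent} is \cite[Conjecture~1.3]{MSS24}.
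\item[$\circ$] By \cite{Kus25}, the trees $\wst^\beta(G)$ and $\mst(G)$ differ in only $o(n)$ edges once $\beta\gg d\log n$. For $0<\alpha<1/3$, these few edges increase the diameter by a power of $n$ on every graph of our families.
\item[$\circ$] The route towards the conjecture proposed in \cite{MSS24} uses the exact structure of the barely supercritical Erd\H{o}s--R\'enyi graph. Our proof takes no information about supercritical percolation as input, which is why it applies to tori.
\end{itemize}
We do not determine the logarithmic factors, and we prove no scaling limit. At the two ends of the interpolation on $K_n$, the bounds of \cite{MSS24,Kus24} are sharper than ours.

\subsection{A criterion for transitive graphs}

Let $G$ be vertex-transitive, and fix a vertex $o$. An edge is \emph{$p$-open} if its label is at most $p$. Let $\tau_p(u,v)$ be the probability that a $p$-open path joins $u$ and $v$. The matrix $\tau_p$ is positive semidefinite, and all its row sums equal the expected cluster size $\chi(p)$. Powers of $\tau_p$ are matrix powers.

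\begin{assum}[with parameter $K\ge2$]\label{assum}
For every $p$ with $\chi(p)\le n^{1/3}/K$,
\begin{itemize}
\item[$\circ$] $\tau_p^3(o,o)\le K$, and
\item[$\circ$] if $\chi(p)\ge K$, then the eigenvalues $1=\theta_1\ge\theta_2\ge\dots\ge\theta_n\ge0$ of $\tau_p/\chi(p)$ satisfy
\[
\sum_{i\ge2}\frac{\theta_i^4}{(1-\theta_i)^2}\le K\big(1+n\chi(p)^{-7/2}\big).
\]
\end{itemize}
\end{assum}

The first condition is the triangle condition \cite{AN84,BCHSS05}, without any smallness requirement. The second says roughly that the dimension is at least seven: on a torus of dimension $D>6$, about $1+n\chi^{-D/2}$ of the $\theta_i$ have order one.

\begin{theorem}\label{thm:main}
There are absolute constants $c,C>0$ with the following property. If a vertex-transitive graph $G$ with $n\ge2$ satisfies Assumption~\ref{assum}, and $\Lambda:=K+\log^2n$, then for every $\beta\in[0,\infty]$,
\[
\P\Big(\Lambda^{-C}\Delta_\beta(G)\le\diam\wst^\beta(G)\le\Lambda^{C}\Delta_\beta(G)\Big)\ge1-Ce^{-c\Lambda}.
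\]
\end{theorem}

\begin{prop}\label{prop:examples}
All large graphs of the families (i)--(iii) satisfy Assumption~\ref{assum} with $K=(\log n)^C$, where $C$ depends only on the family.
\end{prop}

Theorem~\ref{thm:main} is proved in Section~\ref{sec:main} and Proposition~\ref{prop:examples} in Section~\ref{sec:examples}. Together they give Theorem~\ref{thm:examples}.

\subsection{Outline}

The heuristic behind the formula is the one of \cite{MSS24}. Put $x=\beta/d$, and suppose that $1\ll x\ll n^{1/3}$. The edges whose labels are within $1/\beta$ of the critical point have comparable conductances. At the bottom of this window there are about $N=n/x^3$ large clusters, each of size $x^2$ and diameter $x$. The edges of the window join them into a network. If this network is high-dimensional, then a long path of the tree visits about $\sqrt N$ of the clusters, and so has length $x\sqrt N=\sqrt{n/x}$.

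The main task is to prove that the network is high-dimensional, which is Lemma~\ref{lem:hub}. We let the large clusters grow by absorbing small ones, and follow the quadratic form that records their contacts as a matrix martingale. The clusters obstruct each other's growth, but Lemma~\ref{lem:compare} shows that this costs the quadratic form only a polylogarithmic factor.

Several ingredients come from earlier work. Networks of large subcritical clusters are used in \cite{BBN24,BN25} to study the critical window. Treating a random subgraph as a spectral approximation goes back to \cite{SS11}. The passage through a sequence of percolation parameters follows \cite{ABR09,MSS24,Kus24}, and the extra root vertex in Wilson's algorithm follows \cite{PR04,MNS21}. Related recent work on $\Z^D$, which we do not use, concerns reversed Simon--Lieb inequalities \cite{PS26} and the diffusivity of slightly supercritical clusters \cite{GHL26}.

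Subsection~\ref{sub:background} collects the background, and Subsection~\ref{sub:det} states our result on deterministic networks. In Subsection~\ref{sub:results}, we state the main lemmata and deduce Theorem~\ref{thm:main}. The lemmata are proved in Subsection~\ref{sub:lemmata}.

\section{\texorpdfstring{$\wst$}{WST}'s on transitive graphs satisfying the assumption}\label{sec:main}

\subsection{Background}\label{sub:background}

\subsubsection{Conventions}

In this section, $G$ and $\Lambda$ are as in Theorem~\ref{thm:main}. We write $a\lesssim b$ if $a\le\Lambda^Cb$ for an absolute constant $C$, and $a\approx b$ if $a\lesssim b\lesssim a$. The theorem is trivial if $n\lesssim1$. So we assume that $n$ exceeds a large fixed power of $\Lambda$; in particular, $n$ and $\Lambda$ are large.

A quantity is \emph{negligible}, written $\negl$, if it is at most $e^{-c\Lambda}$ for an absolute $c>0$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. Since $\Lambda\ge\log^2n$, we may intersect polynomially many such events, and we do so without comment. By Markov's inequality, if an event holds w.o.p., then its conditional probability given any $\sigma$-field is w.o.p.\ $1-\negl$.

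Paths are self-avoiding, and inequalities between matrices are entrywise. For a matrix $\Gamma$, functions $w,f$ and vertex sets $S,S'$, we write $w(S)=\sum_{v\in S}w(v)$ and
\[
\Gamma(S,S')=\sum_{a\in S,\,v\in S'}\Gamma(a,v),\qquad
\Gamma[f;S]=\sum_{a,v\in S}\Gamma(a,v)\big(f(a)-f(v)\big)^2 .
\]
The number of edges between disjoint sets $S$ and $S'$ is $e(S,S')$. Norms and inner products are taken with respect to the counting measure. The transition matrix of simple random walk on $G$ is $P$. A matrix that is invariant under the automorphisms of $G$ has all its diagonal entries equal to its trace divided by $n$.

\subsubsection{Concentration and eigenvalues}

Let $X_1,X_2,\dots\in[0,b]$ be adapted to a filtration $(\mathcal F_k)$, and put $Y_k=\sum_{j\le k}X_j$ and $\overline Y_k=\sum_{j\le k}\E[X_j\mid\mathcal F_{j-1}]$. The usual exponential supermartingales show that w.o.p., for all $k$,
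\begin{equation}\label{eq:scalar}
Y_k\le2\overline Y_k+\Lambda b\qquad\text{and}\qquad\overline Y_k\le2Y_k+2\Lambda b .
\end{equation}

We also need the matrix Chernoff inequality for adapted sequences \cite{Tro11}. Let $\cD$ be a fixed positive definite quadratic form on a space of dimension at most $n$. Let $X_1,\dots,X_m$ be adapted quadratic forms with $0\le X_j\le b\,\cD$, and define $Y=Y_m$ and $\overline Y=\overline Y_m$ as above. Then
\begin{equation}\label{eq:matrix}
\P\big(\overline Y\ge\mu\cD\text{ holds and }Y\ge\tfrac\mu2\cD\text{ fails}\big)\le ne^{-\mu/(8b)} .
\end{equation}

For a nonnegative quadratic form $\mathcal A$ on a Euclidean space, let $\lambda_k(\mathcal A)$ be its $k$th smallest eigenvalue, or $\infty$ if $k$ exceeds the dimension. Let $\mathcal B$ be another such form, $\Phi$ a linear map between the two spaces, and $\kappa\ge1$. Suppose that $\mathcal B(\Phi f)\le\kappa\mathcal A(f)$ and $\|f\|_2^2\le\kappa(\mathcal A(f)+\|\Phi f\|_2^2)$ for all $f$. Then
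\begin{equation}\label{eq:minmax}
\lambda_k(\mathcal A)\ge\min\{1,\lambda_k(\mathcal B)\}/(2\kappa^2).
\end{equation}
Indeed, if $\lambda_k(\mathcal A)<1/(2\kappa)$, then $\|f\|_2^2\le2\kappa\|\Phi f\|_2^2$ on the span of the first $k$ eigenvectors. The image of this span has dimension $k$, and the min--max principle applies to it.

\subsubsection{Percolation}

The graph of $p$-open edges is $G_p$, its components are the \emph{$p$-clusters}, and $\cC_p(v)$ is the one containing $v$. We write $V_\sigma(p)$ for the union of the $p$-clusters with at least $\sigma$ vertices. Let $\tau_p^S(u,v)$ be the probability that $u$ and $v$ are connected in $G_p\setminus S$; it is zero if $u$ or $v$ lies in $S$. We use the BK inequality and Russo's formula freely.

Let $p(x)$ be the solution of $\chi(p)=x$, and put $p_*=p(n^{1/3}/K)$. The bound $\chi'\le d\chi^2$ of \cite{AN84} gives
\begin{equation}\label{eq:AN}
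p(2x)-p(x)\ge\frac1{2dx}.
\end{equation}

\subsubsection{Electric networks}

Consider a connected network with conductances $\cond$. Put $\cond(v)=\sum_{e\ni v}\cond(e)$ and $\cE(\varphi)=\sum_{uv\in E}\cond(uv)(\varphi(u)-\varphi(v))^2$. By \emph{the walk} we mean the random walk on this network. We use the following facts from \cite[Chapters 2, 4 and 10]{LP16}.
\begin{itemize}
\item[$\circ$] By Wilson's algorithm, the path from $u$ to $v$ in the weighted spanning tree has the law of the loop erasure of the walk from $u$ stopped at $v$. Given this path, the branch from any $z$ has the law of the loop erasure of the walk from $z$ stopped on the path.
\item[$\circ$] The weighted spanning tree of a larger network, restricted to the edges of ours, is stochastically dominated by the weighted spanning tree of ours.
\item[$\circ$] The walk from $u$ crosses $e$ before hitting $v$ with probability at most $2\cond(e)\Reff(u\leftrightarrow v)$, which is the expected number of crossings during a commute.
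\end{itemize}

\subsection{A result for deterministic electric networks}\label{sub:det}

Edges of large conductance trap the walk for very long times, so we measure time only on a set $W\subseteq V$ with $|W|\ge2$. Each visit to $w\in W$ advances a \emph{clock} by an independent exponential time of mean $1/\cond(w)$, and other visits take no time. In clock time, the walk is the Markov chain on $W$ with symmetric generator $-\mathcal L$, where
\[
\langle f,\mathcal Lf\rangle=\min\{\cE(\varphi):\varphi|_W=f\}.
\]
Started from a uniform vertex of $W$, the walk crosses an edge $e$ on average $2\cond(e)/|W|$ times per unit of clock time.

Fix $t\ge1$ with $t^2\ge\sum_{k\ge2}\lambda_k(\mathcal L)^{-2}$. The \emph{killed walk} starts from a uniform vertex of $W$ and stops at an independent exponential clock time of mean $t$. Let $h(B)$ be the probability that it visits $B\subseteq V$. The function $h$ is monotone and subadditive.

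\begin{prop}\label{prop:network}
Consider a connected network on $n$ vertices, with $W$, $t$ and $h$ as above.
\begin{itemize}
\item[a)] For every $B\subseteq V$, we have $|W|\,h(B)\le|B\cap W|+t/\Reff(B\leftrightarrow W\setminus B)$.
\item[b)] Suppose that for every starting vertex, w.o.p., every initial segment of the walk up to clock time $t\Lambda^4$ has a loop erasure with at most $\ell$ vertices. Then w.o.p.\ the weighted spanning tree has diameter $\lesssim\ell$, and it contains a path $\pi$ with both ends in $W$ and $h(\pi)\gtrsim1$.
\end{itemize}
\end{prop}

The proof is in Subsection~\ref{subsub:network}.

\subsection{Proofs of the results}\label{sub:results}

\subsubsection{The main lemmata}

For $S\subseteq V$, a parameter $p$ and $a,v\in S$, we put
\[
J_S(a,v)=\sum_{a'\sim a}\sum_{v'\sim v}\tau_p^S(a',v'),\qquad H_S(a,v)=p\one[a\sim v]+p^2J_S(a,v).
\]
For $a\ne v$, the number $H_S(a,v)$ bounds the probability that $a$ and $v$ are joined by a $p$-open path with no inner vertex in $S$.

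\begin{lemma}\label{lem:compare}
If $\tau_p(z,S)\le M$ for all $z\in S$, then $\tau_p[f;S]\le2M^3H_S[f;S]$ for all $f\colon S\to\mathbb R$.
\end{lemma}

The next definition contains three absolute constants $C_1,C_2,C_3$, which are chosen in this order in Subsection~\ref{sub:lemmata}.

\begin{defi}
A \emph{scale} is a number $x\in[\Lambda^{C_3},n^{1/3}\Lambda^{-C_3}]$. Given a scale, we put
\[
s=x^2\Lambda^{-C_1},\quad\eps_x=\Lambda^{C_2}/x,\quad p_0=p(x),\quad p_1=p(2x),\quad p_2=p_*+\eps_x/d .
\]
A \emph{hub} is a $p_0$-cluster with at least $s$ vertices. A \emph{blob} is a $p_1$-cluster, and it is \emph{central} if it contains a hub. We write $S_0$ for the union of the hubs and $S_1$ for the union of the central blobs. The multigraph $\cH$ has the central blobs as vertices and the $p_2$-open edges between distinct central blobs as edges.
\end{defi}

Our choice of the constants will ensure that $s\ge2$ and $p_*-\eps_x/d\le p_0<p_1\le p_*<p_2\le1$.

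\begin{lemma}\label{lem:hub}
For every scale $x$, the following hold w.o.p.
\begin{itemize}
\item[a)] Some hub has at least $4s$ vertices.
\item[b)] The multigraph $\cH$ has $N\approx n/x^3$ vertices, and the eigenvalues of its Laplacian satisfy $\sum_{k=2}^N\lambda_k^{-2}\lesssim N$. In particular, $S_1$ lies in a single $p_2$-cluster.
\end{itemize}
\end{lemma}

\begin{lemma}\label{lem:hit}
Let $x$ be a scale, $1\le\sigma\le s$ and $\beta<\infty$. Run the walk with conductances $e^{-\beta U_e}$ from any vertex until it hits $S_1$. W.o.p., the blobs of size at least $\sigma$ that it visits before this time have total size $\lesssim x^4/\sigma$.
\end{lemma}

For $\eps>0$, we put $p^-=\max\{0,p_*-\eps/d\}$ and $p^+=\min\{1,p_*+\eps/d\}$. In the next lemma, the exponents hidden in the conclusions may depend on the exponent hidden in the hypothesis.

\begin{lemma}\label{lem:window}
Let $x$ be a scale and $\eps_x\le\eps\lesssim1/x$. There is $\sigma\in[1,s]$ with $\sigma\approx x^2$ for which the following hold w.o.p. Call a blob \emph{large} if it has at least $\sigma$ vertices. An \emph{exit} of a blob $B$ is a $p^+$-open edge from $B$ to a component of $G_{p^+}\setminus B$ with at least $\sigma$ vertices.
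\begin{itemize}
\item[a)] Every $p^+$-open path of length $\ell$ has $\lesssim1+\ell/x$ edges with label above $p^-$. In particular, it meets $\lesssim1+\ell/x$ blobs.
\item[b)] Every $p^+$-open path that meets $k$ large blobs has length $\lesssim(k+1)x$.
\item[c)] Every blob has $\lesssim1$ exits.
\item[d)] There are $\lesssim n/x^3$ large blobs.
\item[e)] Every hub contains two vertices whose distance in $G_{p^+}$ is $\gtrsim x$.
\end{itemize}
\end{lemma}

Lemma~\ref{lem:compare} is proved in Subsection~\ref{subsub:compare}, Lemma~\ref{lem:window} in Subsection~\ref{subsub:paths}, and Lemmata~\ref{lem:hub} and~\ref{lem:hit} in Subsection~\ref{subsub:growth}.

The rest of this subsection is the proof of Theorem~\ref{thm:main}. The case $\beta=\infty$ follows by letting $\beta\to\infty$ with $G$ fixed. So let $\beta<\infty$, and put
\[
\xi:=\max\{\beta,1\}/d,\qquad\text{so that}\qquad\Delta_\beta(G)\approx n^{1/3}+\sqrt{n/(1+\xi)} .
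\]
Multiplying all conductances by a constant changes neither the tree nor the walk.

\subsubsection{Slowly growing \texorpdfstring{$\beta$}{beta}'s}

Suppose that $\xi\le\Lambda^{-C_0}$, where $C_0$ is a large absolute constant. We use the conductances $\cond(e)=\xi e^{-\beta U_e}$. They are at most $\xi$, and their mean lies between $1/(2d)$ and $1/d$.

Let $p=p(K)$ and $q=\tau_p/K$. By Lemma~\ref{lem:reverse} below, $dp\lesssim1$. Hence Lemma~\ref{lem:compare} with $S=V$ gives $\langle\varphi,(I-q)\varphi\rangle\lesssim\langle\varphi,(I-P)\varphi\rangle$. By Assumption~\ref{assum}, treating the eigenvalues $\theta_i\le1/2$ of $q$ separately,
\[
\sum_{k\ge2}\lambda_k(I-P)^{-2}\lesssim\sum_{i\ge2}(1-\theta_i)^{-2}\le4n+16K(1+n)\lesssim n .
\]
By transitivity and the Cauchy--Schwarz inequality, for all $u,v$,
\[
(\varphi(u)-\varphi(v))^2\le\frac4n\sum_{k\ge2}\lambda_k(I-P)^{-1}\,\langle\varphi,(I-P)\varphi\rangle\lesssim\langle\varphi,(I-P)\varphi\rangle .
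\]
For large $C_0$, (\ref{eq:matrix}) now shows that w.o.p.\ $\cE(\varphi)\ge\frac14\langle\varphi,(I-P)\varphi\rangle$ for all $\varphi$. By (\ref{eq:scalar}), w.o.p.\ $\cond(v)\le3$ for all $v$.

We apply Proposition~\ref{prop:network} with $W=V$ and some $t\approx\sqrt n$. By clock time $t\Lambda^4$ the walk makes $\lesssim\sqrt n$ steps w.o.p., so the diameter is $\lesssim\sqrt n$. Every vertex has $h(\{v\})\le(1+3t)/n$, so the path $\pi$ has $\gtrsim\sqrt n$ vertices. This proves the theorem in this case.

\subsubsection{Reaching the hubs}

From now on, $\xi>\Lambda^{-C_0}$ and $\cond(e)=\exp(-\beta(U_e-p_*))$. Put $x_j=2^j\Lambda^{C_3}$. Let $j_*$ be the least $j\ge0$ such that $x_j\ge\Lambda^{C_2}\xi$ or $x_{j+1}$ is not a scale. Then $j_*\lesssim1$, and $x:=x_{j_*}$ satisfies $x\lesssim\xi$. For $j\le j_*$, put
\[
\eps^{(j)}=\eps_{x_j}+\Lambda/\xi\lesssim1/x_j .
\]
Let $p_j^\pm$ be the corresponding values of $p^\pm$, and let $S^{(j)}$ be the set $S_1$ at scale $x_j$.

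We fix labels for which the conclusions of the main lemmata hold at all these scales. Lemma~\ref{lem:window} is used for the pairs $(x_{j+1},\eps^{(j)})$ with $j<j_*$, and for $(x,\eps^{(j_*)})$. Lemma~\ref{lem:hit} is used conditionally on the labels, for all starting vertices, with $\sigma=1$ and with the values of $\sigma$ from Lemma~\ref{lem:window}. Such labels occur w.o.p.

Any $u,v\in S^{(j)}$ are joined by a path with labels at most $p_*+\eps_{x_j}/d$. If $\beta\ge1$, every edge with label above $p_j^+$ therefore has $\cond(e)\Reff(u\leftrightarrow v)\le ne^{-\Lambda}$. If $\beta<1$, there are no such edges. Hence w.o.p.
\begin{equation}\label{eq:stay}
\text{the walk from $u\in S^{(j)}$ crosses only $p_j^+$-open edges until it hits a given $v\in S^{(j)}$.}
\end{equation}
In particular, w.o.p.\ all paths of the tree between vertices of $S^{(j)}$ are $p_j^+$-open. So Lemma~\ref{lem:window}~e) gives, w.o.p.,
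\begin{equation}\label{eq:lowx}
\diam\wst^\beta(G)\gtrsim x .
\end{equation}

Start the walk at any vertex. Let $T_0$ be its hitting time of $S^{(0)}$, and let $T_{j+1}$ be its first visit to $S^{(j+1)}$ from time $T_j$ on. The following statements hold w.o.p. Before $T_0$ the walk visits $\lesssim1$ vertices, by Lemma~\ref{lem:hit} with $\sigma=1$. A hub with $4s$ vertices at scale $x_j$ lies in a hub at scale $x_{j+1}$, so $S^{(j)}$ meets $S^{(j+1)}$. By (\ref{eq:stay}), the walk uses only $p_j^+$-open edges between $T_j$ and $T_{j+1}$. By Lemma~\ref{lem:hit}, it visits $\lesssim1$ large blobs of scale $x_{j+1}$ during this period. By Lemma~\ref{lem:window}~b), every path made of edges crossed in this period has length $\lesssim x_{j+1}$.

The edges of a loop erasure are crossed by the walk in the order in which they appear. A loop erasure is therefore a concatenation of at most one path from each period. We conclude that w.o.p., for every initial segment of the walk,
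\begin{equation}\label{eq:descent}
\text{its loop erasure has length}\ \lesssim x+\ell_*,
\end{equation}
where $\ell_*$ is the length of the longest path made of edges that the segment crosses after $T_{j_*}$.

Below, blobs, exits, $S_1$ and $p^\pm$ refer to $x$ and $\eps^{(j_*)}$.

\subsubsection{Fast-growing \texorpdfstring{$\beta$}{beta}'s}

Suppose that $x<\Lambda^{C_2}\xi$. Then $2x$ is not a scale, so $x\approx n^{1/3}\approx\Delta_\beta(G)$. The lower bound is (\ref{eq:lowx}).

For the upper bound, fix $v\in S_1$, and run the walk from any vertex until it hits $v$. After $T_{j_*}$ it uses only $p^+$-open edges, by (\ref{eq:stay}). By Lemma~\ref{lem:window}~b) and d), every $p^+$-open path has length $\lesssim x$. So (\ref{eq:descent}) shows that w.o.p.\ every vertex is within distance $\lesssim n^{1/3}$ of $v$ in the tree.

\subsubsection{Intermediate \texorpdfstring{$\beta$}{beta}'s}

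In the remaining case, $x\ge\Lambda^{C_2}\xi$. Then $x\approx1+\xi$ and $\Delta_\beta(G)\approx\sqrt{n/x}\approx x\sqrt N$. Since $\beta\eps_x/d\le1$, the $p_2$-open edges have conductance at least $1/3$, and the edges between different blobs have conductance at most $3$. Edges with label above $p^+$ have conductance at most $e^{-\Lambda}$. Edges with label below $p^-$ have resistance at most $e^{-\Lambda}$.

Let $W$ consist of the vertices of central blobs that are incident to an exit of their own blob. Every edge of $\cH$ is an exit of both blobs that it joins. So each central blob contains at least one and $\lesssim1$ vertices of $W$, and $|W|\approx N$.

\emph{The spectrum.} Two vertices $u,v$ of a blob $B$ are joined by a $p_1$-open path in $B$. By Lemma~\ref{lem:window}~b) and a), this path has $\lesssim1$ edges with label above $p^-$, and hence total resistance $\lesssim1$. Thus $(\varphi(u)-\varphi(v))^2\lesssim\cE_B(\varphi)$, where $\cE_B$ is the energy on the edges inside $B$.

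Choose $w_B\in W\cap B$ for each central blob $B$, and put $f(B)=\varphi(w_B)$. Since each blob has $\lesssim1$ exits,
\[
\sum_{BB'\in E(\cH)}(f(B)-f(B'))^2\lesssim\cE(\varphi)\qquad\text{and}\qquad\sum_{w\in W}\varphi(w)^2\lesssim\cE(\varphi)+\|f\|_2^2 .
\]
By (\ref{eq:minmax}) and Lemma~\ref{lem:hub}, we get $\sum_{k\ge2}\lambda_k(\mathcal L)^{-2}\lesssim N$. So we may take $t\approx\sqrt N$ in Proposition~\ref{prop:network}.

\emph{The upper bound.} Follow the walk from $T_{j_*}$ for clock time $t\Lambda^4$. W.o.p.\ it crosses only $p^+$-open edges. Until it reaches $W$, this follows from (\ref{eq:stay}). From then on, it crosses a given edge $e$ at most $2\cond(e)t\Lambda^4$ times on average.

The walk leaves central blobs through their exits at clock rate $\lesssim1$, so w.o.p.\ it does so $\lesssim t$ times. After each of these times, it w.o.p.\ visits $\lesssim1$ large blobs before it is in $S_1$ again, by Lemma~\ref{lem:hit}. Once it is in a central blob, it can reach another large blob only by crossing an exit of that central blob. Altogether it visits $\lesssim t$ large blobs. By Lemma~\ref{lem:window}~b) and (\ref{eq:descent}), the hypothesis of Proposition~\ref{prop:network}~b) holds with $\ell\approx xt$. Hence w.o.p.\ the diameter is $\lesssim x\sqrt N$.

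\emph{The lower bound.} The exits of a blob $B$, together with the edges of label above $p^+$, separate $B$ from $W\setminus B$. Their total conductance is $\lesssim1$, so $h(B)\lesssim N^{-1/2}$ by Proposition~\ref{prop:network}~a). The path $\pi$ of Proposition~\ref{prop:network}~b) therefore meets $\gtrsim\sqrt N$ blobs. Its ends lie in $S_1$, so w.o.p.\ it is $p^+$-open. Lemma~\ref{lem:window}~a) and (\ref{eq:lowx}) give
\[
x\sqrt N\lesssim x+\operatorname{length}(\pi)\lesssim\diam\wst^\beta(G).
\]
This completes the proof of Theorem~\ref{thm:main}.\qed

\subsection{Proofs of the lemmata}\label{sub:lemmata}

\subsubsection{From the spectrum to the tree}\label{subsub:network}

\begin{proof}[Proof of Proposition~\ref{prop:network}]
a) The killed walk makes on average $t\cond(w)/|W|$ steps from each $w\in W$. Suppose that it does not start in $B$. Then its first visit to $B$ follows a step from some $w\in W\setminus B$, with no visit to $W\setminus B$ in between. The claim follows from the identity
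\[
\sum_{w\in W\setminus B}\cond(w)\,\P_w(\text{hit $B$ before returning to }W\setminus B)=1/\Reff(B\leftrightarrow W\setminus B).
\]

b) Take two independent killed walks. Let $Z$ be the sum over $w\in W$ of the product of their clock times spent at $w$. With $g=(\mathcal L+t^{-1}I)^{-1}$,
\[
\E Z=\frac{t^2}{|W|},\qquad
\E Z^2=\sum_{v,w\in W}\Big(\frac{2t\,g(v,w)}{|W|}\Big)^2=\frac{4t^2}{|W|^2}\operatorname{tr}g^2\le\frac{8t^4}{|W|^2}.
\]
So the walks intersect with probability at least $1/8$. By \cite[Lemma~1.2 and the remark after it]{LPS03}, for two independent killed Markov chains with the same transition probabilities, loop-erasing one of them retains at least a fraction $2^{-8}$ of the intersection probability. The loop erasure $\eta$ of a killed walk thus has $\E h(\eta)\ge2^{-11}$, and so $\P(h(\eta)\ge2^{-12})\ge2^{-12}$.

Add a root $\partial$, joined to each vertex of $W$ by an edge of conductance $1/t$. Killing corresponds to a step to $\partial$. Run Wilson's algorithm from $m=\lceil\Lambda\rceil$ independent uniform vertices of $W$, and let $F_j\subseteq V$ be covered by the first $j$ branches. If $h(F_{j-1})<2^{-13}$, then with conditional probability at least $2^{-13}$ the $j$th walk misses $F_{j-1}$ and has a loop erasure with $h\ge2^{-12}$. Hence w.o.p.\ $h(F_m)\ge2^{-13}$. Also $|F_m|\le m\ell$ w.o.p., by the hypothesis.

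It follows that w.o.p.\ one of the $m$ paths from a starting vertex to $\partial$ has $h\ge\zeta:=2^{-13}/m$. With $\partial$ removed, it has both ends in $W$ and at most $m\ell$ vertices. Containing such a path is an increasing event. By stochastic domination, the tree of the original network w.o.p.\ contains such a path $\pi$ as well.

Now let $B$ be any set with $h(B)\ge\zeta$. Since $\lambda_2(\mathcal L)\ge1/t$, the law of the walk at clock time $t\log(2n)$ is at least half the uniform law on $W$, from any start. So the walk hits $B$ within clock time $2t\Lambda$ with probability at least $(\zeta-e^{-\Lambda})/2$. Iterating, it hits $B$ within clock time $t\Lambda^4$ w.o.p.

Fix $u,v,z\in V$, and condition on the tree path between $u$ and $v$. If this path has $h\ge\zeta$, then w.o.p.\ the branch from $z$ has at most $\ell$ vertices. A union bound over $u,v,z$ shows that w.o.p.\ every vertex is within distance $\ell$ of $\pi$. The diameter is then at most $(m+2)\ell$.
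\end{proof}

\subsubsection{Connections that avoid a set}\label{subsub:compare}

\begin{proof}[Proof of Lemma~\ref{lem:compare}]
Write $\tau=\tau_p$. Suppose that an open path joins $u,u'\in S$, and list its vertices in $S$ as $u=z_0,\dots,z_k=u'$. Then
\[
(f(u)-f(u'))^2\le k\sum_{i=1}^k(f(z_{i-1})-f(z_i))^2 .
\]
We bound the factor $k$ by the number of choices of a vertex $z$ from the list. Either $z$ comes no later than $a=z_{i-1}$, or it comes no earlier than $v=z_i$. By the BK inequality, $\tau(u,u')(f(u)-f(u'))^2$ is at most
\[
\sum_{a,v,z\in S}\big[\tau(u,z)\tau(z,a)\tau(v,u')+\tau(u,a)\tau(v,z)\tau(z,u')\big]H_S(a,v)(f(a)-f(v))^2 .
\]
The sum of the bracket over $u,u',z\in S$ is at most $2M^3$.
\end{proof}

\subsubsection{Weights of subcritical clusters}

We combine the tree-graph bounds of \cite{AN84} with an interpolation inequality. Interpolation was applied to the matrix $\tau_p$ in \cite{Hut20}.

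\begin{lemma}\label{lem:moment}
Let $p\le p_*$, $\tau=\tau_p$, $\chi=\chi(p)$ and $w\colon V\to[0,\infty)$. W.o.p., every $p$-cluster $\cC$ satisfies
\[
\text{a)}\ \ w(\cC)\le2\Lambda\big(K\langle w,\tau w\rangle\big)^{1/2},\qquad
\text{b)}\ \ w(\cC)\le2\Lambda\big(\chi\|\tau((\tau w)^2)\|_\infty\big)^{1/2},
\]
where $(\tau w)^2$ is the pointwise square. In particular, $|\cC|\le2\Lambda\chi^2$.
\end{lemma}

\begin{proof}
In each case, we scale $w$ so that the right-hand side equals $\Lambda$. It suffices to show that $\E e^{w(\cC_p(v))}\le2$ for all $v$.

Put $u_k(v)=\E[w(\cC_p(v))^k]/k!$, so that $u_1=\tau w$. If $k\ge2$ points are connected to $v$, then there are a vertex $z$ and a partition of the points into two nonempty groups such that $z$ is connected edge-disjointly to $v$ and to the two groups. By the BK inequality, $u_k\le\frac12\tau\big(\sum_{j=1}^{k-1}u_ju_{k-j}\big)$. Hence $\Sigma_k=u_1+\dots+u_k$, with $\Sigma_0=0$, satisfies
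\[
\Sigma_k\le\tau w+\tfrac12\tau(\Sigma_{k-1}^2).
\]
We show that $\Sigma_k\le1$ for all $k$.

a) Consider the complex powers $\tau^{3z}$. For $\operatorname{Re}z=0$, they have $\ell^2\to\ell^2$ norm at most $1$. For $\operatorname{Re}z=1$, their entries have modulus at most $\tau^3(o,o)\le K$, by the Cauchy--Schwarz inequality. Stein's interpolation theorem at $z=1/3$ gives $\|\tau\|_{3/2\to3}\le K^{1/3}$. Since $\langle g,\tau w\rangle^2\le\langle g,\tau g\rangle\langle w,\tau w\rangle$, duality gives
\[
\|\tau w\|_3\le K^{1/6}\langle w,\tau w\rangle^{1/2}=\tfrac12K^{-1/3}.
\]
So $\|\Sigma_k\|_3\le\frac12K^{-1/3}+\frac12K^{1/3}\|\Sigma_{k-1}\|_3^2$. By induction, $\|\Sigma_k\|_\infty\le\|\Sigma_k\|_3\le K^{-1/3}$.

b) Now $\tau((\tau w)^2)\le1/(4\chi)$. If $\Sigma_{k-1}\le\tau w+1/(2\chi)$, then
\[
\Sigma_k\le\tau w+\tau((\tau w)^2)+\frac1{4\chi}\le\tau w+\frac1{2\chi}.
\]
This is at most $1$, because $(\tau w)^2\le\tau((\tau w)^2)\le1/4$. The last claim of the lemma is b) for $w\equiv1$.
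\end{proof}

Put $\Theta_p=(I+P)\tau_p(I+P)$. This matrix dominates $\tau_p$, $\tau_pP$ and $P\tau_pP$, and has row sums $4\chi(p)$. Its ordered eigenvalues are at most four times those of $\tau_p$. So for $p\le p_*$ and $w=\Theta_p(z,\cdot)$,
\begin{equation}\label{eq:theta}
\langle w,\tau_pw\rangle\le\Theta_p^3(z,z)\le64K .
\end{equation}
By Lemma~\ref{lem:moment}~a), w.o.p.
\begin{equation}\label{eq:M}
\Theta_{p_*}(z,\cC)\le M:=16\Lambda^2\qquad\text{for all $z\in V$ and all $p_*$-clusters $\cC$.}
\end{equation}

\begin{lemma}\label{lem:reverse}
For $0<p<p'\le p_*$, we have
\[
(1-p/p')\,\tau_p^2\le M\tau_{p'}+\negl\qquad\text{and}\qquad(1-p/p')\,\chi(p)\le2M .
\]
Moreover, $1/2\le dp_*\lesssim1$, $1-p_*\gtrsim1$, and $p_*-p(x)\lesssim1/(dx)$ for $1<x\le n^{1/3}/K$.
\end{lemma}

\begin{proof}
Let $S$ be a set with $\tau_p(z,S)\le M$ for all $z$, and let $v\notin S$. Splitting a path to $v$ at its last vertex in $S$ gives
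\[
\tau_p(S,v)\le Mp\sum_{a\in S}\sum_{a'\sim a}\tau_p^S(a',v).
\]
Take $S=\cC_p(u)$, which has the required property w.o.p.\ by (\ref{eq:M}). The expectation of the double sum is the expected number of closed pivotal edges for the connection of $u$ and $v$. By Russo's formula, it is at most $\frac{d}{dp}\tau_p(u,v)$. If $v\in S$, we use $\tau_p(S,v)\le M$ instead. Therefore
\[
\tau_p^2(u,v)=\E\,\tau_p(\cC_p(u),v)\le M\frac{d}{dp}\big(p\,\tau_p(u,v)\big)+\negl .
\]
Integrating from $p$ to $p'$ gives the first claim. Summing over $v$ gives $\chi^2\le2M(p\chi)'$, that is, $-(1/(p\chi))'\ge1/(2Mp^2)$. Integrating this gives the second claim.

We have $dp_*\ge1/2$, since $\chi(p)\le1/(1-dp)$ for $dp<1$. Also $dp_*/2\le\chi(p_*/2)\le4M$. The bound on $p_*-p(x)$ now follows from the second claim. Finally, ordering the vertices by their distance from $o$ gives $K\ge\tau_{p_*}^2(o,o)\ge\sum_{k=0}^{n-1}p_*^{2k}$, and so $1-p_*\gtrsim1$.
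\end{proof}

\begin{lemma}\label{lem:union}
For $p\le p_*$, $\sigma\ge1$ and $w\ge0$, w.o.p.
\[
w(V_\sigma(p))\lesssim\chi(p)\|w\|_1/\sigma+\langle w,\tau_pw\rangle^{1/2}.
\]
\end{lemma}

\begin{proof}
Go through the vertices in order, and mark each independently with probability $\min\{1,\Lambda/\sigma\}$. Reveal the cluster of each marked vertex, unless it is already revealed. W.o.p.\ all of $V_\sigma(p)$ gets revealed. The weight revealed at $v$ has conditional mean at most $(\Lambda/\sigma)(\tau_pw)(v)$. By Lemma~\ref{lem:moment}~a), truncating these weights at some $b\lesssim\langle w,\tau_pw\rangle^{1/2}$ changes nothing w.o.p. Now apply (\ref{eq:scalar}).
\end{proof}

\subsubsection{Paths and exits near the critical point}\label{subsub:paths}

The next proof uses a change of measure along an exploration; compare \cite{Hut22}.

\begin{lemma}\label{lem:disjoint}
Let $p\le p_*$ and $r\ge1$. W.o.p., every $p$-cluster $\cC$ contains $\lesssim|\cC|/r^2$ vertex-disjoint $p$-open paths with $r$ vertices each.
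\end{lemma}

\begin{proof}
The claim is trivial for $r\lesssim1$. So let $\delta=\Lambda^C/r\le1/2$ with a large $C$, and put $\tilde p=(1-\delta)p$ and $k=\lceil\Lambda\rceil$. By Lemma~\ref{lem:reverse}, we may assume that $r-1\ge ek\chi(\tilde p)$. Choose the first vertex and $k$ further vertices of a path, and apply the BK inequality. This shows that a $\tilde p$-open path with $r$ vertices exists with probability at most
\[
n\chi(\tilde p)^k\Big/\binom{r-1}{k}\le ne^{-k}\le e^{-\Lambda/2}.
\]
By the BK inequality again, $j$ disjoint such paths exist with probability at most $e^{-j\Lambda/2}$.

Let $\mathcal A$ be the event that the cluster of a given vertex has at most $m$ vertices and contains $j\ge1$ disjoint open paths with $r$ vertices. It is decided by an exploration that queries at most $dm$ edges. Under $\P_{\tilde p}$, the likelihood ratio of $\P_p$ for this exploration has second moment at most
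\[
\Big(1+\frac{(p-\tilde p)^2}{\tilde p(1-\tilde p)}\Big)^{dm}\le\exp(\Lambda^{C'}\delta^2m),
\]
because $dp\lesssim1$ and $1-p\gtrsim1$. By the Cauchy--Schwarz inequality, $\P_p(\mathcal A)^2\le\exp(\Lambda^{C'}\delta^2m-j\Lambda/2)$. This is negligible if $j\ge\Lambda^{C'}\delta^2m$. A union bound over the vertex, $m$ and $j$ finishes the proof.
\end{proof}

\begin{lemma}\label{lem:super}
Let $\eps>0$, and let $p^+$ be defined from $\eps$.
\begin{itemize}
\item[a)] For every integer $1\le r\le1/\eps$, w.o.p.\ all balls of radius $r$ in $G_{p^+}$ have $\lesssim r^2$ vertices.
\item[b)] For $\sigma\ge1$ and $w\ge0$, w.o.p.\ $w(V_\sigma(p^+))\lesssim(\sigma^{-1/2}+\eps)\|w\|_1+\langle w,\tau_{p_*}w\rangle^{1/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
a) Put $p=(1-1/(2r))p_*$, so that $\chi(p)\lesssim r$. Given $G_{p^+}$, each of its paths of length at most $r$ is $p$-open with probability at least $(p/p^+)^r\ge\frac12(1+2\eps)^{-r}\ge1/15$. So the ball around $v$ has at most $15\,\E[|\cC_p(v)|\mid G_{p^+}]$ vertices. This is w.o.p.\ $\lesssim r^2$, by Lemma~\ref{lem:moment}.

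b) The claim is trivial if $\eps\gtrsim1$ or $\sigma\lesssim1$. Otherwise, by decreasing $\sigma$, we may assume that $\sigma\le\eps^{-2}$. By a), there is an integer $r\approx\sqrt\sigma$ with $1\le r\le1/\eps$ such that w.o.p.\ all balls of radius $r$ have fewer than $\sigma$ vertices. Then every vertex of $V_\sigma(p^+)$ starts a $p^+$-open path of length $r$.

Take $p$ as in a), and let $Z$ be the set of vertices that start a $p$-open path of length $r$. We get $w(V_\sigma(p^+))\le15\,\E[w(Z)\mid G_{p^+}]$ w.o.p. By Lemma~\ref{lem:disjoint}, w.o.p.\ $Z\subseteq V_{\sigma'}(p)$ for some $\sigma'\gtrsim r^2$. Lemma~\ref{lem:union} gives the claim.
\end{proof}

Taking $w\equiv1$ and $\eps=\sigma^{-1/2}$ in b), we get $\P(|\cC_{p_*}(o)|\ge\sigma)\lesssim\sigma^{-1/2}$ for $\sigma\le n^{2/3}$. Hence $\E\min\{|\cC_{p_*}(o)|,\sigma\}\lesssim\sqrt\sigma$ in this range. \emph{We fix $C_1$} so large that $s=x^2\Lambda^{-C_1}$ satisfies, for all $x\le n^{1/3}$,
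\begin{equation}\label{eq:s}
\E\min\{|\cC_{p_*}(o)|,4s\}\le x/4 .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:window}]
a) We prove the bound $\lesssim1+\eps\ell$, which is trivial if $\eps\gtrsim1$. Otherwise, Lemma~\ref{lem:reverse} gives $\delta\le1/2$ with $\delta\lesssim\eps$ such that $p=(1-\delta)p^-$ satisfies $2\eps\chi(p)\le1/e$.

Consider sequences of $k$ distinct oriented edges with labels in $(p^-,p^+]$, in which consecutive edges are linked by disjoint $p$-open paths avoiding these edges. By the BK inequality, such a sequence exists with probability at most $n(2\eps)^k\chi(p)^{k-1}\le ne^{-k}$.

Now condition on $G_{p^-}$ and $G_{p^+}$. A $p^+$-open path of length $\ell$ with $k$ labels above $p^-$ yields such a sequence with probability at least $(1-\delta)^\ell\ge e^{-2\delta\ell}$. So such a path exists with probability at most $ne^{2\delta\ell-k}$, which is negligible for $k\ge2\delta\ell+\Lambda$. The claim on blobs follows from $p^-\le p_1$.

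b) Take a $p^+$-open path with $\ell\ge x$ vertices, and delete its edges with label above $p_1$. By a), at most $\Lambda^C\ell/x$ pieces remain. Put $r=\lceil x/(2\Lambda^C)\rceil\approx x$. The pieces with fewer than $r$ vertices cover at most $\ell/2$ vertices. So the path contains at least $\ell/(4r)$ disjoint $p_1$-open paths with $r$ vertices.

By Lemma~\ref{lem:disjoint}, a blob $B$ contains at most $\Lambda^{C'}|B|/r^2$ of these. We define
\[
\sigma=\max\{1,\min\{s,r^2\Lambda^{-C'}\}\}.
\]
Then only large blobs contain any of them, and each contains $\lesssim1$, because $|B|\lesssim x^2$. Thus $\ell/r\lesssim k$.

c) Condition on the blob $B$ of a given vertex. We may assume that $|B|\lesssim x^2$ and, by (\ref{eq:M}), that $\Theta_{p_*}(z,B)\le M$ for all $z$. The function $w=P\one_B$ then has $\|w\|_1\lesssim x^2$ and $\langle w,\tau_{p_*}w\rangle\le M|B|\lesssim x^2$.

Let $Z$ be the union of the components of $G_{p^+}\setminus B$ with at least $\sigma$ vertices. The labels in $G\setminus B$ are still i.i.d.\ uniform, so $Z$ is stochastically dominated by an unconditioned copy of $V_\sigma(p^+)$. By Lemma~\ref{lem:super}~b), w.o.p.\ $e(B,Z)=d\,w(Z)\lesssim dx$. Given $B$ and $Z$, these edges are $p^+$-open independently with probability $(p^+-p_1)/(1-p_1)\lesssim1/(dx)$. Now apply (\ref{eq:scalar}).

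d) Lemma~\ref{lem:union} with $w\equiv1$ gives $|V_\sigma(p_1)|\lesssim n/x+\sqrt{nx}\lesssim n/x$.

e) If $x\lesssim1$, any two vertices of the hub will do. Otherwise, Lemma~\ref{lem:super}~a) gives $r\approx x$ such that all balls of radius $r$ in $G_{p^+}$ have fewer than $s$ vertices.
\end{proof}

\subsubsection{The hubs are evenly spread}

\begin{lemma}\label{lem:spread}
There is an absolute constant $C_4$ such that, for every scale $x$ and every probability vector $w$ with $x^3\|w\|_2^2\le\Lambda^{-C_4}$, w.o.p.\ $w(V_{4s}(p_0))\gtrsim1/x$.
\end{lemma}

\begin{proof}
Write $\tau=\tau_{p_0}$. Sample $m=\lceil\Lambda^3x\rceil$ independent vertices from $w$, and reveal their $p_0$-clusters in turn. Let $\Omega$ be the set revealed so far. Each step increases $(\tau w)(\Omega)$ by an amount of conditional mean at most $\langle w,\tau^2w\rangle\le x^2\|w\|_2^2$. By Lemma~\ref{lem:moment}~a), w.o.p.\ every increase is $\lesssim\langle w,\tau^3w\rangle^{1/2}\le(x^3\|w\|_2^2)^{1/2}$. So for large $C_4$, (\ref{eq:scalar}) gives $(\tau w)(\Omega)\le1/2$ throughout, w.o.p.

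By the BK inequality, $\tau^\Omega(v,V)\ge x(1-\tau(v,\Omega))$. As long as $(\tau w)(\Omega)\le1/2$, the next step therefore reveals at least $x/2$ vertices on average. By (\ref{eq:s}), clusters with fewer than $4s$ vertices contribute at most $x/4$ to this mean. Clusters with more than $2\Lambda x^2$ vertices contribute a negligible amount. So the step reveals a cluster with at least $4s$ vertices with conditional probability at least $1/(10\Lambda x)$.

By (\ref{eq:scalar}), w.o.p.\ at least $m/(20\Lambda x)-\Lambda$ samples lie in $V_{4s}(p_0)$. Conditioning on the labels first, (\ref{eq:scalar}) also shows that w.o.p.\ at most $2m\,w(V_{4s}(p_0))+\Lambda$ samples do. Comparing the two bounds proves the lemma.
\end{proof}

We now introduce a lower level. Let $A$ be a power of $\Lambda$, to be fixed in the proof of Lemma~\ref{lem:hub}, and put
\[
y=x/A,\qquad\hat p=p(y),\qquad\hat\tau=\tau_{\hat p},\qquad q=\frac{\tau_{p(y/8)}}{y/8},\qquad Q=q^2 .
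\]
From here on, $J_S$ and $H_S$ refer to the parameter $\hat p$. \emph{Until $A$ is fixed, no exponent hidden in $\lesssim$ depends on $A$, $C_2$ or $C_3$.} We take $C_3$ so large in terms of $A$ that $y\ge8KA$ and, by Assumption~\ref{assum},
\begin{equation}\label{eq:slack}
\frac{x^3}{n}\Big(1+\sum_{i\ge2}\frac{\theta_i^4}{(1-\theta_i)^2}\Big)\le\frac{2Kx^3}{n}+\frac{K(8A)^{7/2}}{\sqrt x}\le\Lambda^{-C_4}
\end{equation}
both for the eigenvalues of $q$ and for those of $\hat\tau/y$. Below, $\theta_i$ denotes the eigenvalues of $q$.

Apply Lemma~\ref{lem:reverse} and (\ref{eq:AN}) to the three doublings of the susceptibility from $y/8$ to $y$. Each time, the square of the normalized two-point matrix is $\lesssim$ the next normalized matrix, up to a negligible error. Hence
\begin{equation}\label{eq:smooth}
yQ^4\lesssim\hat\tau+\negl .
\end{equation}

By (\ref{eq:slack}), the probability vectors $w=Q(z,\cdot)$ and $w=y^{-2}(\hat\tau^2P)(z,\cdot)$ satisfy $x^3\|w\|_2^2\le\Lambda^{-C_4}$. In particular, $\langle w,\tau_{p_1}w\rangle^{1/2}\le2/x$. Note also that $S_1\subseteq V_s(p_1)$. So Lemmata~\ref{lem:spread} and~\ref{lem:union}, together with (\ref{eq:theta}), show that w.o.p., for all $z$,
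\begin{gather}
1/x\lesssim Q(z,V_{4s}(p_0))\le Q(z,S_0)\le Q(z,S_1)\lesssim1/x,\label{eq:even}\\
\Theta_{p_1}(z,S_1)\lesssim1\qquad\text{and}\qquad(\hat\tau^2P)(z,S_1)\lesssim y^2/x .\label{eq:sparse}
\end{gather}

\begin{defi}
A set $Z$ is \emph{sparse} if (\ref{eq:sparse}) holds with $Z$ in place of $S_1$, with the same exponents. The collection of hubs is \emph{typical} if $S_0$ is sparse and $Q(z,S_0)$ obeys the two outer bounds of (\ref{eq:even}) for all $z$. For a function $f$ on $S_0$ that is constant on each hub, we put
\[
\cD(f)=x^{-1}Q^4[f;S_0]\qquad\text{and}\qquad F(z)=\frac{\sum_{a\in S_0}Q(z,a)f(a)}{Q(z,S_0)}\quad(z\in V).
\]
\end{defi}

Subsets of sparse sets are sparse. We will compare the Laplacian of $\cH$ with $\cD$. The next lemma compares $\cD$ with $I-q$.

\begin{lemma}\label{lem:target}
If the hubs are typical, then for all such $f$ and all $a,v\in S_0$,
\[
\langle F,(I-q)F\rangle\lesssim x^3\cD(f),\qquad
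\sum_{u\in S_0}f(u)^2\lesssim x^2\cD(f)+\frac{\|F\|_2^2}{x},\qquad
(f(a)-f(v))^2\lesssim\cD(f).
\]
\end{lemma}

\begin{proof}
Jensen's inequality and $Q(z,S_0)\gtrsim1/x$ give
\[
Q^2[F;V]\lesssim x^2Q^4[f;S_0]=x^3\cD(f).
\]
The left-hand side is $2\langle F,(I-q^4)F\rangle\ge2\langle F,(I-q)F\rangle$, which proves the first claim. In the same way,
\begin{equation}\label{eq:close}
\sum_{u\in S_0}\sum_{z\in V}Q^3(u,z)(f(u)-F(z))^2\lesssim xQ^4[f;S_0]=x^2\cD(f).
\end{equation}
The second claim follows, since $Q^3(z,S_0)\lesssim1/x$.

Every hub has $\gtrsim x^2$ vertices. By (\ref{eq:close}) and Jensen's inequality, it contains a vertex $u$ with $(f(u)-Q^3F(u))^2\lesssim\cD(f)$. Let $\overline F$ be the mean of $F$ over $V$. By the Cauchy--Schwarz inequality, transitivity and (\ref{eq:slack}),
\[
(Q^3F(u)-\overline F)^2\le\langle F,(I-q)F\rangle\cdot\frac1n\sum_{i\ge2}\frac{\theta_i^{12}}{1-\theta_i}\lesssim\cD(f).
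\]
So $(f-\overline F)^2\lesssim\cD(f)$ on every hub, which gives the third claim.
\end{proof}

\subsubsection{Growing the hubs}\label{subsub:growth}

We condition on the hubs and explore the rest of the graph. At each stage, the explored set $\Omega\supseteq S_0$ is a union of $p_0$-clusters. We have some information on the labels of the edges touching $\Omega$. About the other labels we know only the event $\mathcal N_\Omega$ that $G_{p_0}\setminus\Omega$ has no component with $s$ or more vertices. Put $\delta=p_1-p_0$, so that $\delta\ge1/(2dx)$ by (\ref{eq:AN}).

Let $aa'$ be an edge with $a\in\Omega$ and $a'\notin\Omega$, whose label is known only to exceed $p_0$. To \emph{test} it means to ask whether it is $p_1$-open. If it is, we reveal $\cC=\cC_{p_0}(a')$ and $\hat\cC=\cC_{\hat p}(a')\subseteq\cC$, and we add $\cC$ to $\Omega$.

Each test comes with a \emph{target} $Z\subseteq\Omega$, chosen beforehand. Its \emph{yield} is $\hat\cC$ if the edge is $p_1$-open and $e(\hat\cC,Z)\le b$, where $b$ is given by the next lemma. Otherwise the yield is empty.

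\begin{lemma}\label{lem:test}
If $A$ is a large enough power of $\Lambda$, there is $b\approx dy/\sqrt A$, with $b\ge1$, such that every test with a sparse target satisfies
\[
\P(z\text{ belongs to the yield}\mid\text{the past})\ge\frac\delta2\,\hat\tau^\Omega(a',z)-\negl\qquad\text{for all }z\notin\Omega .
\]
\end{lemma}

\begin{proof}
The edge is $p_1$-open with conditional probability at least $\delta$, independently of the labels in $G\setminus\Omega$. We first treat these labels as i.i.d.\ uniform, ignoring $\mathcal N_\Omega$, and take clusters in $G\setminus\Omega$.

Put $w=P\one_Z$. By sparseness, $\hat\tau w\lesssim1$, and so $\hat\tau((\hat\tau w)^2)\lesssim\hat\tau^2w\lesssim y^2/x$. Lemma~\ref{lem:moment}~b) gives, w.o.p.,
\[
e(\hat\cC,Z)=d\,w(\hat\cC)\lesssim d\,(y^3/x)^{1/2}=dy/\sqrt A .
\]
This defines $b$. Also $|\hat\cC|\le2\Lambda y^2$ w.o.p. Given $\hat\cC$, each of its boundary edges is $p_0$-open with probability $(p_0-\hat p)/(1-\hat p)\lesssim1/(dy)$, and leads to at most $x$ further vertices on average. So if $|\hat\cC|\le2\Lambda y^2$, then $\E[|\cC|\mid\hat\cC]\lesssim xy=x^2/A$. For large $A$, Markov's inequality gives $\P(|\cC|<s\mid\hat\cC)\ge1/2$. Hence the event
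\[
\mathcal A=\{z\in\hat\cC,\ e(\hat\cC,Z)\le b,\ |\cC|<s\}
\]
has probability at least $\frac12\hat\tau^\Omega(a',z)-\negl$.

Conditioning on $\mathcal N_\Omega$ can only increase this probability. Indeed, $\mathcal A\cap\{\cC=S\}$ depends only on the edges touching $S$, and $\mathcal N_\Omega\subseteq\mathcal N_{\Omega\cup S}$. Therefore
\[
\P(\mathcal A\cap\mathcal N_\Omega)=\sum_S\P(\mathcal A,\ \cC=S)\,\P(\mathcal N_{\Omega\cup S})\ge\P(\mathcal A)\,\P(\mathcal N_\Omega).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hub}]
Part a) follows from (\ref{eq:even}). Summing (\ref{eq:even}) over $z$ gives $|S_1|\approx n/x$. Every central blob has $\approx x^2$ vertices w.o.p., so $N\approx n/x^3$.

\emph{First, we count the contacts between the growing hubs.} Condition on a typical collection of hubs. Start from $\Omega=S_0$. As long as an untested edge leaves $\Omega$, test the first such edge in a fixed order, with the current set $\Omega$ as target. At the end, $\Omega=S_1$.

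Let $f$ be constant on each hub. We extend $f$ as we go: when a test of $aa'$ adds a cluster, this cluster gets the value $f(a)$. The extension is linear in $f$. We regard all quadratic forms below as forms in $f$ modulo constants. On this space $\cD$ is positive definite, by Lemma~\ref{lem:target}. Put
\[
\cT(f)=\sum_{uv\in E:\ u,v\in S_1}(f(u)-f(v))^2 .
\]

With a test of $aa'$ we associate the form $X(f)=\sum(f(a)-f(v))^2$. Here the sum is over the edges $vz$ such that $v\in\Omega$ before the test and $z$ belongs to the yield. By Lemma~\ref{lem:target}, $X\lesssim b\,\cD$. Different tests involve different edges, so these forms add up to at most $\cT$. After the last test, we append the terms of $\cT$ one by one as further increments. They are predictable, and each is $\lesssim\cD$. In the notation of (\ref{eq:matrix}), we have $Y\le2\cT$.

Suppose that $S_1$ turns out to be sparse, which holds w.o.p. Then every target was sparse. By Lemma~\ref{lem:test} and $\hat\tau^\Omega\ge\hat\tau^{S_1}$, a test of $aa'$ contributes to $\overline Y(f)$ at least
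\[
\frac\delta2\sum_{v\in\Omega}\sum_{v'\sim v}\hat\tau^{S_1}(a',v')(f(a)-f(v))^2-\negl\cdot\cD(f).
\]
Every edge leaving $S_1$ is tested. When the later of two such edges is tested, the inner endpoint of the earlier one is already in $\Omega$. So each unordered pair of them is counted, and
\[
\overline Y(f)\ge\cT(f)+\frac\delta4J_{S_1}[f;S_1]-\negl\cdot\cD(f).
\]
On the other hand, (\ref{eq:smooth}), Lemma~\ref{lem:compare} and sparseness give
\[
xy\,\cD(f)\lesssim\hat\tau[f;S_0]\le\hat\tau[f;S_1]\lesssim H_{S_1}[f;S_1]=2\hat p\,\cT(f)+\hat p^2J_{S_1}[f;S_1].
\]
The negligible error of (\ref{eq:smooth}) was absorbed here using the third bound of Lemma~\ref{lem:target}. Since $\hat p\lesssim1/d$ and $\hat p^2/\delta\lesssim x/d$, the last two displays imply $\overline Y\gtrsim dy\,\cD$.

The increments are $\lesssim(dy/\sqrt A)\,\cD$, and none of the hidden exponents depends on $A$. \emph{We fix $A$} so large that Lemma~\ref{lem:test} applies and the right-hand side of (\ref{eq:matrix}) is at most $ne^{-\Lambda}$. We conclude that w.o.p.
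\begin{equation}\label{eq:touch}
\cT\gtrsim dx\,\cD .
\end{equation}

\emph{Next, we sprinkle.} Condition on $G_{p_1}$ and on the labels of its edges. This determines the exploration above. The edges of $G$ are then $p_2$-open independently, each with probability at least $p_2-p_1\ge\Lambda^{C_2}/(dx)$. Let $\cT_2$ be the part of $\cT$ that comes from $p_2$-open edges. Each of its terms is $\lesssim\cD$. \emph{We fix $C_2$} so large that (\ref{eq:touch}) and (\ref{eq:matrix}) give $\cT_2\ge\cD$ w.o.p., and that $p_*-\eps_x/d\le p_0$. Then \emph{we fix $C_3$} so large that $y\ge8KA$, (\ref{eq:slack}), $s\ge2$, $p_1\le p_*$ and $p_2\le1$ all hold. Lemma~\ref{lem:reverse} allows both choices.

\emph{Finally, we compare eigenvalues.} A function $g$ on the central blobs defines a function $f$ on the hubs, whose extension equals $g(B)$ on each central blob $B$. So $\cT_2(f)$ is the Laplacian form of $\cH$ at $g$. Since $\sum_{u\in S_0}f(u)^2\ge s\|g\|_2^2$, Lemma~\ref{lem:target} shows that the map $\Phi g=x^{-3/2}F$ satisfies
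\[
\langle\Phi g,(I-q)\Phi g\rangle\lesssim\cT_2(f)\qquad\text{and}\qquad\|g\|_2^2\lesssim\cT_2(f)+\|\Phi g\|_2^2 .
\]
By (\ref{eq:minmax}), the Laplacian eigenvalues of $\cH$ satisfy $\lambda_k\gtrsim1-\theta_k$. With (\ref{eq:slack}), this gives
\[
\sum_{k=2}^N\lambda_k^{-2}\lesssim4N+16\sum_{i\ge2}\frac{\theta_i^4}{(1-\theta_i)^2}\lesssim N.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hit}]
Now that $A$ is fixed, $y\approx x$ and $b\lesssim dx$. Condition on a typical collection of hubs, and start from $\Omega=S_0$. We generate the walk and the labels together. If the walk is in $S_0$, we stop. Whenever it is at a vertex $v\notin\Omega$, we do the following.
\begin{itemize}
\item[$\circ$] We add $\cC_{p_0}(v)$ to $\Omega$. We then test, with target $S_0$, the edges leaving $\Omega$ from the vertices added in this round, until none is left.
\item[$\circ$] We ask, one at a time, whether the edges between the new vertices and $S_0$ are $p_1$-open. If one of them is, then $v\in S_1$ and we stop.
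\item[$\circ$] Otherwise the new vertices form the blob of $v$, which is not central. We reveal the labels of all edges touching it, and run the walk until it leaves the revealed blobs.
\end{itemize}
Each question of the second step has a positive answer with conditional probability at least $\delta$. So w.o.p.\ at most $\Lambda/\delta$ negative answers occur before we stop.

Consider the end of any round in which we did not stop, and put $\Omega'=\Omega\setminus S_0$. The following bounds hold w.o.p., for all such rounds at once. By the previous paragraph, $e(\Omega',S_0)\le\Lambda/\delta\lesssim dx$. For each test, let $X\le b$ be the number of edges between its yield and $S_0$. These numbers add up to at most $e(\Omega',S_0)$. By (\ref{eq:scalar}), their conditional means add up to $\lesssim dx$.

Every edge from $\Omega'$ to $V\setminus\Omega$ has been tested. By Lemma~\ref{lem:test}, the conditional means therefore add up to at least $\frac\delta2J_\Omega(\Omega',S_0)-\negl$. Hence $J_\Omega(\Omega',S_0)\lesssim d^2x^2$, and
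\[
H_\Omega(\Omega',S_0)=\hat p\,e(\Omega',S_0)+\hat p^2J_\Omega(\Omega',S_0)\lesssim x^2 .
\]

Let $\Omega''=\Omega'\cap V_\sigma(p_1)$ be the set whose size we want to bound. By (\ref{eq:smooth}) and typicality, $\hat\tau(z,S_0)\gtrsim1$ for all $z$. Any path from $\Omega''$ to $S_0$ contains a segment from $\Omega'$ to $S_0$ with no inner vertex in $\Omega$. So the BK inequality gives
\[
|\Omega''|\lesssim\hat\tau(\Omega'',S_0)\le\max_a\hat\tau(a,\Omega'')\cdot H_\Omega(\Omega',S_0)\cdot\max_v\hat\tau(v,S_0).
\]
The last factor is $\lesssim1$ by sparseness. The first is at most $\max_a\Theta_{p_1}(a,V_\sigma(p_1))$, which is w.o.p.\ $\lesssim x^2/\sigma$ by Lemma~\ref{lem:union} and (\ref{eq:theta}). Thus $|\Omega''|\lesssim x^4/\sigma$.
\end{proof}

\section{The assumption is satisfied by high-dimensional graphs}\label{sec:examples}

We prove Proposition~\ref{prop:examples} in this section. Note that Assumption~\ref{assum} remains true when $K$ is increased.

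\subsection{Expanders and the hypercube}

\begin{lemma}\label{lem:flat}
Let $1\le m\le n^{1/4}$ and $K=Cm^4$, where $C$ is a large absolute constant. Suppose that whenever $\chi(p)\le n^{1/3}/K$, there is a symmetric matrix $R\ge0$ with constant row sums at most $m$ such that
\begin{equation}\label{eq:flat}
\tau_p(u,v)\le R(u,v)+\frac{9\chi(p)}{8n}\qquad\text{for all }u,v .
\end{equation}
Then Assumption~\ref{assum} holds with parameter $K$.
\end{lemma}

\begin{proof}
Write $\chi=\chi(p)$. For $k\le4$, expanding (\ref{eq:flat}) gives
\begin{equation}\label{eq:flatk}
\tau_p^k\le R^k+O\big((m+\chi)^k/n\big).
\end{equation}
Since $R^k(o,o)\le m^k$, the first condition follows.

Let $\chi\ge K$. The difference of the two sides of (\ref{eq:flat}) is a symmetric nonnegative matrix with row sums at most $m+\chi/8$. So $\tau_p$ has norm at most $2m+\chi/8$ on functions of mean zero, and $\theta_2\le1/2$. The sum in the second condition is thus at most $4n\tau_p^4(o,o)/\chi^4\le4nm^4\chi^{-4}+O(1)$.
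\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:examples} for expanders]
Put $m=\lceil6\gamma^{-1}\log n\rceil$, $a=1/(10m)$ and $\tilde P=(I+P)/2$. All entries of $\tilde P^m$ are at most $1/n+n^{-3}$. Suppose that $dp\le1+a$. From $\tau_p\le I+dpP\tau_p$ we get $\tau_p\le\frac12I+(1+a)\tilde P\tau_p$. Iterating this $m$ times gives (\ref{eq:flat}) with $R=\sum_{k<m}\tilde P^k$, since $e^{1/10}<9/8$.

It remains to show that $\chi((1+a)/d)>n^{1/3}/K$. Suppose not. The entries of $P$ are at most $1/d$, and $d\gg m^4$. So (\ref{eq:flatk}) gives, for all $p\le(1+a)/d$,
\[
(P\tau_p^3)(o,o)\le m^3/d+O\big((m+\chi(p))^3/n\big)\le a/2 .
\]
The inequality $\chi'\ge d\chi^2\big(1-(P\tau_p^3)(o,o)\big)$ of \cite{AN84} then gives $1/\chi(p)\le1-(1-a/2)dp$. The right-hand side is negative at $dp=1+a$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:examples} for the hypercube]
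Let $p_c$ be the critical value of \cite{HN17}, for which $\chi(p_c)$ is a fixed multiple of $n^{1/3}$. It is shown there that $p_c=1/(d-1)+O(d^{-3})$. Moreover, there is $m_0=O(d\log d)$ such that, for all $p\le p_c$ and all $u,v$, an open path of length at least $m_0$ joins $u$ and $v$ with probability at most $(1+o(1))\chi(p)/n$; see \cite[Lemma~3.13]{HN17} and \cite[(24)]{BBN24}.

Let $R(u,v)$ be the probability that a shorter open path joins them. Its row sums are at most $1+\sum_{1\le k<m_0}d(d-1)^{k-1}p_c^k\le3m_0$. So Lemma~\ref{lem:flat} applies with $m=3m_0$.
\end{proof}

\subsection{Tori}

In this subsection, constants may depend on the lattice, and $\lesssim$ hides powers of $\log L$. Let $p_c$, $\bar\tau_p(v)$ and $\bar\chi(p)$ be the critical value, the two-point function and the susceptibility of $\Z^D$. Put $\eps=p_c-p$ and $\langle v\rangle=\max\{1,\|v\|_\infty\}$. We identify the torus with $[-L/2,L/2)^D\cap\Z^D$.

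Under our hypothesis on $\bar\tau_{p_c}$, the susceptibility $\bar\chi(p)$ has order $1/\eps$ \cite{AN84}. Theorems~1.1 and~1.3 of \cite{HMS23} then give constants $A_1,A_2>0$ such that
\begin{align}
\bar\tau_p(v)&\le g(v):=C\langle v\rangle^{2-D}e^{-c\sqrt\eps\langle v\rangle}&&\text{for }\eps\ge0,\label{eq:T1}\\
\tau_p(0,v)&\le g(v)+C/(\eps n)&&\text{for }\eps>0,\label{eq:T2}\\
\tau_p(0,v)&\ge c/(\eps n)&&\text{for }A_2n^{-1/3}\le\eps\le A_1L^{-2}\text{ and }\langle v\rangle\ge C.\label{eq:T3}
\end{align}

\begin{proof}[Proof of Proposition~\ref{prop:examples} for tori]
Let $K$ be a large power of $\log L$, and let $\chi(p)\le n^{1/3}/K$. By (\ref{eq:T3}) and monotonicity, $\eps\ge A_2n^{-1/3}$. By (\ref{eq:T2}), $\chi(p)\le C/\eps$.

\emph{The diagrams.} On the torus, $\|g\|_1\le C/\eps$ and $(g*g)(v)\le C\langle v\rangle^{4-D}e^{-c\sqrt\eps\langle v\rangle}$. Since $D\ge7$, expanding (\ref{eq:T2}) gives
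\begin{align*}
\tau_p^3(0,0)&\le C\sum_v\langle v\rangle^{6-2D}+\frac{C}{\eps^3n}\le C,\\
\tau_p^4(0,0)&\le C\sum_v\langle v\rangle^{8-2D}e^{-c\sqrt\eps\langle v\rangle}+\frac{C}{\eps^4n}\le C\eps^{-1/2}+\frac{C}{\eps^4n}.
\end{align*}
The first line proves the first condition of Assumption~\ref{assum}.

\emph{The eigenvalues near one.} Now let $\chi(p)\ge K$, so that $\eps\le(\log L)^{-10}$. The eigenvalues $\theta(k)$ of $\tau_p/\chi(p)$ are indexed by $k\in(2\pi/L)\Z^D\cap(-\pi,\pi]^D$, and
\[
1-\theta(k)=\frac1{\chi(p)}\sum_v\tau_p(0,v)(1-\cos(k\cdot v)).
\]
If $\eps\le A_1L^{-2}$, then (\ref{eq:T3}) gives $\chi(p)\ge c/\eps$ and $1-\theta(k)\ge c$ for all $k\ne0$.

If $\eps>A_1L^{-2}$, put $\eps'=\eps\log^4L$ and $p'=p_c-\eps'$. Russo's formula and the BK inequality give $\bar\tau_{p_c}(v)-\bar\tau_{p'}(v)\le C\eps'\langle v\rangle^{4-D}$. So $\bar\tau_{p'}(v)\ge c\langle v\rangle^{2-D}$ for $\langle v\rangle\le\rho:=c'/\sqrt{\eps'}$, where $1\le\rho\le L/4$. By (\ref{eq:T1}), the $p'$-cluster of the origin in $\Z^D$ leaves $[-L/4,L/4]^D$ with probability at most $e^{-c\log^2L}$. Hence on the torus
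\[
\tau_p(0,v)\ge\tau_{p'}(0,v)\ge c\rho^{2-D}\qquad\text{for }\langle v\rangle\le\rho .
\]
It follows that $\chi(p)\ge c\rho^2\gtrsim1/\eps$ and $1-\theta(k)\gtrsim\min\{1,\rho^2|k|^2\}$. Moreover,
\[
\sum_{0<|k|\le1/\rho}(\rho|k|)^{-4}\le Cn\rho^{-D}\lesssim n\eps^{7/2}.
\]

In both cases, $\chi(p)\approx1/\eps$ and
\[
\sum_{k\ne0}\frac{\theta(k)^4}{(1-\theta(k))^2}\lesssim n\eps^{7/2}+\sum_k\theta(k)^4=n\eps^{7/2}+\frac{n\tau_p^4(0,0)}{\chi(p)^4}\lesssim1+n\chi(p)^{-7/2}.
\]
The hidden powers of $\log L$ do not depend on $K$, so this proves the second condition.
\end{proof}

\section*{Statement on AI use}\addcontentsline{toc}{section}{Statement on AI use}

This paper, including its proofs, was produced by an AI system.

\begin{thebibliography}{BCHSS05}\small

\bibitem[ABGM17]{ABGM17} L.~Addario-Berry, N.~Broutin, C.~Goldschmidt and G.~Miermont. The scaling limit of the minimum spanning tree of the complete graph. \emph{Ann. Probab.} 45, 2017.

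\bibitem[ABR09]{ABR09} L.~Addario-Berry, N.~Broutin and B.~Reed. Critical random graphs and the structure of a minimum spanning tree. \emph{Random Structures Algorithms} 35, 2009.

\bibitem[AN84]{AN84} M.~Aizenman and C.~M.~Newman. Tree graph inequalities and critical behavior in percolation models. \emph{J. Stat. Phys.} 36, 1984.

\bibitem[AS21]{AS21} L.~Addario-Berry and S.~Sen. Geometry of the minimal spanning tree of a random 3-regular graph. \emph{Probab. Theory Related Fields} 180, 2021.

\bibitem[BBN24]{BBN24} A.~Blanc-Renaudie, N.~Broutin and A.~Nachmias. The scaling limit of critical hypercube percolation. arXiv:2401.16365.

\bibitem[BCHSS05]{BCHSS05} C.~Borgs, J.~T.~Chayes, R.~van der Hofstad, G.~Slade and J.~Spencer. Random subgraphs of finite graphs: I. The scaling window under the triangle condition. \emph{Random Structures Algorithms} 27, 2005.

\bibitem[BN25]{BN25} A.~Blanc-Renaudie and A.~Nachmias. Critical percolation on the discrete torus in high dimensions. arXiv:2512.19672.

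\bibitem[FH17]{FH17} R.~Fitzner and R.~van der Hofstad. Mean-field behavior for nearest-neighbor percolation in $d>10$. \emph{Electron. J. Probab.} 22, 2017.

\bibitem[GHL26]{GHL26} C.~Gu, T.~Hutchcroft and X.~Li. Diffusivity and metric exponents for slightly supercritical percolation in high dimensions. arXiv:2611.30115.

\bibitem[Har08]{Har08} T.~Hara. Decay of correlations in nearest-neighbor self-avoiding walk, percolation, lattice trees and animals. \emph{Ann. Probab.} 36, 2008.

\bibitem[HHS03]{HHS03} T.~Hara, R.~van der Hofstad and G.~Slade. Critical two-point functions and the lace expansion for spread-out high-dimensional percolation and related models. \emph{Ann. Probab.} 31, 2003.

\bibitem[HMS23]{HMS23} T.~Hutchcroft, E.~Michta and G.~Slade. High-dimensional near-critical percolation and the torus plateau. \emph{Ann. Probab.} 51, 2023. arXiv:2107.12971.

\bibitem[HN17]{HN17} R.~van der Hofstad and A.~Nachmias. Hypercube percolation. \emph{J. Eur. Math. Soc.} 19, 2017.

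\bibitem[Hut20]{Hut20} T.~Hutchcroft. The $L^2$ boundedness condition in nonamenable percolation. \emph{Electron. J. Probab.} 25, 2020.

\bibitem[Hut22]{Hut22} T.~Hutchcroft. On the derivation of mean-field percolation critical exponents from the triangle condition. \emph{J. Stat. Phys.} 189, 2022.

\bibitem[K\'us24]{Kus24} \'A.~K\'usz. The diameter of random spanning trees interpolating between the UST and the MST of the complete graph. arXiv:2410.18269.

\bibitem[K\'us25]{Kus25} \'A.~K\'usz. The local limit of weighted spanning trees on balanced networks. arXiv:2512.25001.

\bibitem[LP16]{LP16} R.~Lyons and Y.~Peres. \emph{Probability on Trees and Networks}. Cambridge University Press, 2016.

\bibitem[LPS03]{LPS03} R.~Lyons, Y.~Peres and O.~Schramm. Markov chain intersections and the loop-erased walk. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 39, 2003.

\bibitem[MNS21]{MNS21} P.~Michaeli, A.~Nachmias and M.~Shalev. The diameter of uniform spanning trees in high dimensions. \emph{Probab. Theory Related Fields} 179, 2021.

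\bibitem[MSS23]{MSS23} L.~Makowiec, M.~Salvi and R.~Sun. Diameter of uniform spanning trees on random weighted graphs. arXiv:2311.01808.

\bibitem[MSS24]{MSS24} L.~Makowiec, M.~Salvi and R.~Sun. Random spanning trees in random environment. arXiv:2410.16830.

\bibitem[PR04]{PR04} Y.~Peres and D.~Revelle. Scaling limits of the uniform spanning tree and loop-erased random walk on finite graphs. arXiv:math/0410430.

\bibitem[PS26]{PS26} R.~Panis and B.~Schapira. On reversing the Simon--Lieb inequality in high-dimensional percolation. arXiv:2605.30299.

\bibitem[SS11]{SS11} D.~A.~Spielman and N.~Srivastava. Graph sparsification by effective resistances. \emph{SIAM J. Comput.} 40, 2011.

\bibitem[Tro11]{Tro11} J.~A.~Tropp. User-friendly tail bounds for matrix martingales. ACM Technical Report 2011-01, California Institute of Technology, 2011.

\end{thebibliography}

\end{document}
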